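\documentclass[a4paper,12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\x{\times} \def\but{\setminus} \def\emptyset{\varnothing}
\DeclareMathOperator{\Lk}{Lk} \DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Constructible duals, collapsing, and undecidability in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Melikhov proved that a compact polyhedron is collapsible if and only if one of its triangulations has a constructible dual poset. We determine how much retriangulation each implication requires. One requires none: a cell complex with constructible dual is itself collapsible, and for simplicial complexes this condition lies strictly between nonevasiveness and collapsibility. For the other, one barycentric subdivision suffices in dimension two, whereas from dimension three on there is no computable bound on the number of subdivisions, or even on the size of the smallest suitable triangulation.

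In fact, collapsibility of $3$-dimensional polyhedra is undecidable, and there is a collapsible $3$-dimensional polyhedron that no algorithm can recognize. In particular, the homeomorphism problem for $3$-dimensional simplicial complexes is undecidable.
\end{abstract}

\maketitle

\part{INTRODUCTION}

When collapsibility of a polyhedron is characterized by the existence of a special triangulation, two questions arise. What can be said about that triangulation itself? And how hard is it to find? We answer both, in every dimension, for the characterization given by S.~A.~Melikhov \cite{M}.

The first answer is pure combinatorics, and occupies Part \ref{part-comb}. The second, in Part \ref{part-three}, comes from encoding the word problem of a group in a pair of $3$-balls glued by a branched covering. It also applies to other characterizations of collapsibility, such as those in \cite{vdV} and \cite{Go}: in dimension three, none of them can be tested by an algorithm.

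\section{Collapsible polyhedra and constructible duals}

Polyhedra are compact, and maps and isotopies are PL unless we say otherwise. As in \cite{M}, a \emph{cell complex} is a finite CW-complex whose attaching maps are PL embeddings, and it is identified with its poset of nonempty cells. We write $|K|$ for its polyhedron, $\#K$ for its number of cells, $K^*$ for the dual poset, $K^\flat$ for the barycentric subdivision and $K^{\flat k}$ for the $k$th iterate of the latter.

An element $\sigma$ of a poset is \emph{free} if exactly one element $\tau$ is greater than $\sigma$; then $(\sigma,\tau)$ is a \emph{free pair}. A cell complex $K$ is \emph{collapsible} if successive removals of free pairs reduce it to a vertex. In that case the polyhedron $|K|$ is collapsible in the PL sense. Conversely, by Whitehead's theorem \cite{Wh}, every triangulation of a collapsible polyhedron has a collapsible simplicial subdivision.

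\subsection{Constructible dual}
Following \cite{M}, a finite poset $P$ is \emph{constructible} in either of two cases. The first is that $P$ has a greatest element. The second is that $P$ is a union of order ideals $Q$ and $R$ such that $Q$, $R$ and $Q\cap R$ are constructible, and each maximal element of $Q\cap R$ is covered both by a maximal element of $Q$ and by a maximal element of $R$.

\begin{theorem}[{Melikhov \cite[Theorem 1.1]{M}}]\label{melikhov}
For a polyhedron $X$, the following are equivalent:

(i) $X$ is collapsible;

(ii) $X$ has a triangulation $K$ with $K^*$ constructible;

(iii) $X$ has a cellulation $K$ with $K^*$ constructible.
\end{theorem}

The proof of (iii)$\Rightarrow$(i) in \cite{M} goes through zipping and PL transversality, and produces a collapse of the polyhedron, not of $K$. The proof of (i)$\Rightarrow$(ii) gives no control over the triangulation.

\subsection{A fixed complex}
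A simplicial complex is \emph{nonevasive} \cite{KSS} if it is a single vertex, or has a vertex whose link and deletion are both nonevasive.

\begin{theorem}\label{fixed}
(a) Let $K$ be a cell complex with $K^*$ constructible. Then $K$ collapses, without subdivision, onto any of its vertices. If $K$ is not a point, it has at least two free cells.

(b) If $K$ is a nonevasive simplicial complex, then $K^*$ is constructible.

(c) There is a $2$-dimensional simplicial complex that is collapsible but has non-constructible dual, and there is one that has constructible dual but is evasive.
\end{theorem}

Welker \cite{We} proved that the barycentric subdivision of a collapsible simplicial complex is nonevasive. So for simplicial complexes
\begin{equation}\label{chain}
K^*\text{ constructible}\ \Longrightarrow\ K\text{ collapsible}\ \Longrightarrow\ (K^\flat)^*\text{ constructible}.
\end{equation}
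The second implication is also proved in \cite{M}. Together with Whitehead's theorem, Theorem \ref{fixed}(a) and \eqref{chain} contain Theorem \ref{melikhov}. By \cite[Theorem 1.5]{M}, part (a) also says that a cell complex which zips onto a point is collapsible. The count of free cells extends an observation of Adiprasito, Benedetti and Lutz on nonevasive complexes \cite[\S2]{ABL}.

\subsection{The cost of retriangulation}
If $K$ is a simplicial complex and $|K|$ is collapsible, then some $K^{\flat k}$ is collapsible, by a theorem of Adiprasito and Benedetti \cite{AB}. Hence some $K^{\flat k}$ has a constructible dual. One would like a bound on $k$, or at least on the size of some triangulation as in Theorem \ref{melikhov}.

\begin{theorem}\label{effective}
Fix $d$, and let $K$ range over the simplicial complexes of dimension at most $d$. The following are equivalent:

(i) $d\le 2$;

(ii) there is an algorithm deciding whether the polyhedron $|K|$ is collapsible;

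(iii) there is a computable function $\mu$ such that, whenever $|K|$ is collapsible, $(K^{\flat k})^*$ is constructible for some $k\le\mu(\#K)$;

(iv) there is a computable function $\nu$ such that, whenever $|K|$ is collapsible, it has a cellulation with constructible dual and at most $\nu(\#K)$ cells.

For $d=2$ one can take $\mu=1$, but not $\mu=0$.
\end{theorem}

That (ii) holds for $d\le2$ is well known. That it fails for $d\ge5$ follows from S.~P.~Novikov's theorem on the unrecognizability of spheres \cite{VKF} (see also \cite{FHK}): puncturing his homology spheres gives manifolds each of which is either a ball or not simply connected. We have not found the cases $d=3$ and $d=4$ in the literature.

In dimension three, Goodrick showed that no fixed number of barycentric subdivisions makes every triangulated ball collapsible \cite{Gr}. Tancer showed that collapsibility of a given $3$-complex, with no subdivision allowed, is NP-complete \cite{Ta}. For $3$-manifolds, collapsibility of the polyhedron amounts to being a ball, which is decidable by Rubinstein and Thompson \cite{Ru}, \cite{Th}.

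\subsection{An unrecognizable polyhedron}
The failure of (ii) and (iii) for $d=3$ comes from the following result.

\begin{theorem}\label{main}
Let $G$ be a group given by a finite presentation. There is an algorithm that converts each word $w$ in the generators into a triangulated contractible $3$-dimensional polyhedron $X_w$, so that the following are equivalent:

(i) $w=1$ in $G$;

(ii) $X_w$ is PL homeomorphic to $X_\emptyset$, the polyhedron of the empty word;

(iii) $X_w$ is collapsible.
\end{theorem}

By the Novikov--Boone theorem \cite{No}, \cite{Bo}, we may take $G$ with unsolvable word problem. Moreover, homeomorphic $3$-dimensional polyhedra are PL homeomorphic (E.~M.~Brown \cite{Br}). Thus we obtain

\begin{corollary}\label{homeo}
There is a collapsible $3$-dimensional polyhedron $X$ such that no algorithm decides whether a given contractible $3$-dimensional simplicial complex is homeomorphic to $X$. This holds for PL and for topological homeomorphism.
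\end{corollary}

The dimension is again optimal, since the homeomorphism problem is decidable for $2$-complexes \cite{OWW}. It is also decidable for closed orientable $3$-manifolds \cite{Ku}, and undecidable for $4$-manifolds by Markov's theorem (see \cite{FHK}). Our polyhedra are not manifolds, and we prove nothing about the open problem of recognizing the $4$-ball.

\subsection{Scheme of the proof}
Theorem \ref{fixed}(a) is proved in two steps.

$\bullet$ The final pieces of any construction of $K^*$ correspond bijectively to the cells of $K$ (\S\ref{trees}).

$\bullet$ Under this bijection, the construction prescribes a collapse of $K$ (\S\ref{collapsing}).

Theorem \ref{main} takes three more.

$\bullet$ Given a loop $\ell$ and a graph $\Gamma$ in a contractible polyhedron $Y$, we attach an arc and a disc so that the result can collapse only if $\ell$ is null-homotopic in $Y\but\Gamma$ (\S\ref{locks}). Dunce hats with one free edge play a similar part in \cite{ABL}, as do Bing's houses in \cite{Ta}.

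$\bullet$ Gluing two $3$-balls by the map $z\mapsto z^{m+1}$ gives a collapsible $Y$ containing a graph whose complement has fundamental group $G$. Each word $w$ is represented by a loop $\ell_w$ (\S\ref{balls}).

$\bullet$ If $w=1$, Birman's point-pushing \cite{Bi} gives a homeomorphism of $Y$ that takes $\ell_\emptyset$ to $\ell_w$ (\S\ref{pushing}). The algebra behind this step is the idea of Mihailova's construction \cite{Mi}: a relation of $G$ is witnessed by one element of a free group with prescribed images under two homomorphisms.

Theorem \ref{effective} is deduced in \S\ref{bounds}.

\part{CONSTRUCTIBILITY WITHOUT SUBDIVISION}\label{part-comb}

\section{Construction trees}\label{trees}

Let $K$ be a cell complex with $K^*$ constructible. We will use only the following properties of $K$, which hold in every finite regular CW-complex.

\begin{enumerate}
\item[(K1)] The minimal cells are the vertices, and if $x$ covers $y$, then $\dim x=\dim y+1$.
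\item[(K2)] Each edge has two vertices. If $u<y$ and $\dim y=\dim u+2$, then exactly two cells lie strictly between $u$ and $y$.
\item[(K3)] $\sum_{y\le x}(-1)^{\dim y}=1$ for each cell $x$.
\end{enumerate}

\subsection{Construction tree}
Fix a construction of $K^*$ and read it in $K$. It is a finite rooted tree whose nodes are labelled by upper sets (upward closed subsets) of $K$; we refer to a node by its label. The root is $K$, and each leaf has a least element. Each inner node $P$ has three children $Q$, $R$ and $Q\cap R$, where $P=Q\cup R$, and each element of $\min(Q\cap R)$ covers an element of $\min Q$ and an element of $\min R$. Here $\min$ denotes the set of minimal elements.

The \emph{depth} of a node is the number of passages to an intersection on the path to it from the root.

\begin{lemma}\label{minimal}
(a) At an inner node, $\min Q$ misses $R$, $\min R$ misses $Q$, and $\min P=\min Q\sqcup\min R$.

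(b) If $P$ has depth $k$, then $\min P$ is the set of all $k$-cells in $P$.
\end{lemma}

\begin{proof}[Proof. (a)]
An element of $\min Q$ lying in $R$ would be minimal in $Q\cap R$, and so would cover an element of $Q$, which is absurd. Since $R$ is an upper set, nothing below an element of $\min Q$ lies in $R$ either. Thus $\min Q\subset\min P$, and likewise for $R$. An element of $\min P$ is minimal in whichever of $Q$, $R$ contains it.
\end{proof}

\begin{proof}[(b)]
By (a), (K1) and induction from the root, all elements of $\min P$ have dimension $k$. The other elements of $P$ then have larger dimension.
\end{proof}

For a node $P$ and a cell $x$, let $n_P(x)$ be the number of leaves with least element $x$ in the subtree rooted at $P$.

\begin{lemma}\label{count}
Let $P$ be a node of depth $k$.

(a) $n_K(x)=1$ for each cell $x$.

(b) $n_P(u)=1$ for each $u\in\min P$.

(c) A $(k+1)$-cell of $P$ lies above at most two elements of $\min P$.
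\end{lemma}

\begin{proof}
Writing $1_P$ for the indicator function of $P$, we have
\begin{equation}\label{euler}
\sum_{y\le x}(-1)^{\dim y-k}\,n_P(y)=1_P(x)\qquad\text{for all }x\in K.
\end{equation}
For a leaf this holds by Lemma \ref{minimal}(b). It passes from the children to the parent, because $n_P=n_Q+n_R+n_{Q\cap R}$ and $1_P=1_Q+1_R-1_{Q\cap R}$.

Comparing \eqref{euler} for $P=K$ with (K3), we get (a) by induction on $\dim x$. Since $n_P$ vanishes outside $P$, taking $x=u$ gives (b). If $x$ is a $(k+1)$-cell of $P$ lying above $j$ elements of $\min P$, then \eqref{euler} reads $j-n_P(x)=1$. As $n_P(x)\le n_K(x)=1$, this gives (c).
\end{proof}

\subsection{Core of a node}
Define subsets $C(P)\subset P$ by setting $C(K)=K$ and, at each inner node,
$$C(Q)=C(P)\but R,\qquad C(R)=C(P)\but Q,\qquad C(Q\cap R)=C(P)\cap Q\cap R.$$
These three sets partition $C(P)$. So the cores of the leaves partition $K$.

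\begin{lemma}\label{two}
Let $P$ have depth $k$, and let $x\in C(P)$. Then every $(k+1)$-cell $y\in P$ with $y\le x$ lies above exactly two elements of $\min P$.
\end{lemma}

\begin{proof}
For the root this is (K2). Assume it for an inner node $P$ of depth $k$. If $x\in C(Q)$, then no cell $\le x$ lies in $R$, so $P$ and $Q$ coincide below $x$, and the assertion holds for $Q$. The case of $R$ is symmetric.

Now let $x\in C(Q\cap R)$, and let $y\le x$ be a $(k+2)$-cell of $Q\cap R$. By (K2), the number of chains $u<z<y$ with $u\in\min Q$ is even. The middle term of such a chain is a $(k+1)$-cell of $P$ below $x$. By assumption, each $(k+1)$-cell $z<y$ of $P$ lies above exactly two elements of $\min P=\min Q\sqcup\min R$. Thus $z$ occurs in an odd number of our chains exactly when one of the two is in $Q$ and the other in $R$, that is, exactly when $z\in\min(Q\cap R)$.

Hence $y$ lies above an even number of elements of $\min(Q\cap R)$. This number is positive, and by Lemma \ref{count}(c) it is at most two.
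\end{proof}

The first assertion of the next corollary is mentioned without proof, in other terms, in \cite{M}.

\begin{corollary}\label{cores}
The core of a leaf consists of its least element alone. For every node $P$ we have $\min P\subset C(P)$.
\end{corollary}

\begin{proof}
Let $P$ be a leaf with least element $u$. If $x\in C(P)$ and $x\ne u$, then a cell $y\le x$ covering $u$ contradicts Lemma \ref{two}. So $C(P)\subset\{u\}$. By Lemma \ref{count}(a) there are exactly $\#K$ leaves. Since their cores partition $K$, none is empty.

It follows that for any node $P$, the core $C(P)$ is the set of least elements of the leaves in its subtree. By Lemma \ref{count}(b) this set contains $\min P$.
\end{proof}

\section{Collapsing and evasiveness}\label{collapsing}

\begin{proof}[Proof of Theorem \ref{fixed}(a)]
We show, by induction from the leaves, that for each node $P$ and each $v\in\min P$ the poset $C(P)$ can be reduced to $\{v\}$ by removing free pairs. For $P=K$ this is the required collapse. For a leaf there is nothing to do.

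At an inner node we may assume that $v\in\min Q$. Pick an $e\in\min(Q\cap R)$, and a $u\in\min R$ covered by $e$. By Corollary \ref{cores}, $e\in C(Q\cap R)$, $u\in C(R)$ and $v\in C(Q)$. Since $C(Q\cap R)$ is an upper set of $C(P)$, its reduction to $\{e\}$ can be carried out in $C(P)$. This leaves $C(Q)\cup\{e\}\cup C(R)$.

No element of $C(Q)$ is comparable with an element of $C(R)$. By Lemmas \ref{minimal} and \ref{count}(c), $e$ lies above exactly two elements of $P$, namely $u$ and an element of $\min Q$. So we may next reduce $C(R)$ to $\{u\}$, then remove the free pair $(u,e)$, and finally reduce $C(Q)$ to $\{v\}$.

The same induction shows that the core of an inner node $P$ has at least two free elements. If $Q\cap R$ is an inner node, the free elements of its core are free in $C(P)$. Otherwise $C(P)=C(Q)\cup\{e\}\cup C(R)$. If $R$ is a leaf, then $u$ is free in $C(P)$. If it is not, then $C(R)$ has a free element other than $u$, and this element is free in $C(P)$. By symmetry, $C(Q)$ supplies a second one.
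\end{proof}

Let $K$ be a simplicial complex, $\sigma$ a simplex of $K$ or the empty set, and $V$ a set of vertices of the link $\Lk\sigma$, where $\Lk\emptyset=K$. Write $L(\sigma,V)$ for the full subcomplex of $\Lk\sigma$ on $V$, and put
$$U(\sigma,V)=\{\tau\in K\mid\tau\supset\sigma,\ \tau\cap V\ne\emptyset\}.$$
The next lemma, with $\sigma=\emptyset$ and $V$ the set of all vertices, is Theorem \ref{fixed}(b).

\begin{lemma}\label{nonevasive}
If $L(\sigma,V)$ is nonevasive, then $U(\sigma,V)^*$ is constructible.
\end{lemma}

\begin{proof}
We use induction on $\#V$. If $V=\{a\}$, then $\sigma\cup\{a\}$ is the least element of $U(\sigma,V)$. Otherwise pick an $a\in V$ whose link and deletion in $L(\sigma,V)$ are nonevasive. The deletion is $L(\sigma,V\but\{a\})$. The link is $L(\sigma\cup\{a\},V')$, where $V'$ is its vertex set.

Now $U(\sigma,V)$ is the union of the upper sets $U(\sigma,V\but\{a\})$ and $U(\sigma,\{a\})$, whose intersection is $U(\sigma\cup\{a\},V')$. All three have constructible duals by induction. A minimal element $\sigma\cup\{a,b\}$ of the intersection covers $\sigma\cup\{b\}$ and $\sigma\cup\{a\}$, which are minimal in the two parts.
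\end{proof}

The following two examples prove Theorem \ref{fixed}(c).

\begin{example}\label{sigma}
For each $d\ge2$, Adiprasito, Benedetti and Lutz constructed a collapsible simplicial $d$-complex $\Sigma_d$ with only one free face \cite[\S2]{ABL}. By Theorem \ref{fixed}(a), $\Sigma_d^*$ is not constructible.
\end{example}

\begin{example}
Let $K$ have the triangles
$$124,\ 125,\ 126,\ 134,\ 145,\ 236,\ 256,\ 345,\ 346,\ 356.$$
The links of the vertices $1,\dots,6$ are graphs containing, respectively, the cycles $245$, $156$, $456$, $135$, $12634$ and $235$. So $K$ is evasive. (A collapsible evasive complex on six vertices was found earlier by Bj\"orner.)

Put $Q=U(\emptyset,\{1,2\})$ and $R=U(\emptyset,\{3,4,5,6\})$. The full subcomplexes on these two vertex sets are cones, hence nonevasive, so $Q^*$ and $R^*$ are constructible by Lemma \ref{nonevasive}. The poset $Q\cap R$ consists of the eight edges joining the two vertex sets and of the first seven triangles. It is isomorphic to the face poset of a tree: the path $13,14,15,25,26,23$, with $24$ joined to $14$ and $16$ joined to $26$. Hence $(Q\cap R)^*$ is constructible too. Each of the eight edges covers a vertex in $Q$ and a vertex in $R$, so $K^*$ is constructible.
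\end{example}

\part{DIMENSION THREE}\label{part-three}

\section{Locks}\label{locks}

\subsection{Locked polyhedron}
Let $Y$ be a contractible polyhedron. Suppose that it contains a simple closed curve $\ell$, a connected graph $\Gamma$ disjoint from $\ell$, and an arc $e$ that runs from a point $u\in\ell$ to a point $v\in\Gamma$ and otherwise misses $\ell\cup\Gamma$. Regard $\ell$ as a loop at $u$, and fix a closed edge path $\gamma$ in $\Gamma$, based at $v$, that traverses every edge.

Attach to $Y$ a new arc $b$ from $u$ to $v$, and then a disc $E$ along the closed path
$$\omega=e\,\gamma\,b^{-1}\,\ell\,b\,\gamma\,b^{-1}\,\ell.$$
Denote the resulting polyhedron by $X(Y,\ell)$; the data $\Gamma$, $e$, $\gamma$ will always be clear from the context. Note that $\omega$ passes once along $e$, and at least twice along every other edge of $\ell\cup e\cup b\cup\Gamma$.

\begin{lemma}\label{lock}
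Let $X=X(Y,\ell)$.

(a) $X$ is contractible.

(b) If $X$ is collapsible, then $\ell$ is null-homotopic in $Y\but\Gamma$.

(c) Suppose that $Y$ collapses onto $Y_1\cup e\cup Y_2$, where $Y_1\supset\ell$ and $Y_2\supset\Gamma$ are disjoint collapsible polyhedra that miss the interior of $e$. Then $X$ is collapsible.
\end{lemma}

\begin{proof}[Proof. (a)]
The union $Y\cup b$ is homotopy equivalent to a circle, and the exponent sum of $b$ in $\omega$ is $-1$.
\end{proof}

\begin{proof}[(b)]
By Whitehead's theorem, $X$ has a collapsible triangulation in which $Y$, $\ell$, $\Gamma$, $e$ and $b$ are subcomplexes. In a collapse of it, consider the first step that removes a triangle of $E$. The earlier steps cannot remove any face of a triangle of $E$. So they form a collapse of $Y$ onto a subcomplex $Y'$ containing $\ell\cup e\cup\Gamma$. In particular, $Y'$ is contractible.

Our triangle is a maximal simplex, so it is removed together with a free edge $\eta$. Every edge of a triangle of $E$ that is not contained in $e$ lies in at least two triangles of $E$. Hence $\eta\subset e$, and $\eta$ lies in no triangle of $Y'$.

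Since $Y'$ is contractible, deleting the interior of $\eta$ splits it into two components, one at each end of $\eta$. Both are retracts of $Y'$, hence contractible. One of them contains $\ell$ and the other contains $\Gamma$. Thus $\ell$ lies in a contractible subset of $Y\but\Gamma$.
\end{proof}

\begin{proof}[(c)]
The given collapse does not affect $\ell\cup e\cup\Gamma$, so it can be performed in $X$. After that, $E$ collapses from its free edge $e$, leaving $Y_1\cup b\cup Y_2$. A collapsible polyhedron collapses onto any of its points, so this union collapses onto the arc $b$.
\end{proof}

\section{Two balls and a branched covering}\label{balls}

\begin{lemma}\label{presentation}
Every finitely presented group has a presentation $\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$ in which each relator has the form $x_{i_1}\cdots x_{i_l}$ with $l\ge1$ and $i_1<\dots<i_l$.
\end{lemma}

\begin{proof}
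Take a finite presentation whose relators are nonempty and of length at most $k$, where $k\ge3$. For each letter $y$ (a generator or the inverse of one) and each $s=1,\dots,k$, introduce a generator $[y,s]$. List these in order of increasing $s$. As relators take the words $[y,s][y^{-1},t]$ for $s<t$, and the word $[y_1,1]\cdots[y_l,l]$ for each old relator $y_1\cdots y_l$.

The first family says that $[y,s]=[y^{-1},t]^{-1}$ whenever $s\ne t$. Since $k\ge3$, it follows that $[y,s]$ does not depend on $s$ and is inverse to $[y^{-1},s]$. So we have presented the same group.
\end{proof}

From now on $G$ is presented in this way. Words in the old generators are rewritten letter by letter.

\subsection{The disc}
Let $D$ be a convex polygon with centre $0$, and let $D'\subset\Int D$ be a smaller concentric copy of it. Let $f\colon\tilde D\to D$ be the cone over the connected $(m+1)$-fold covering of $\partial D$. Thus $\tilde D$ is a disc, and $f$ is a PL version of $z\mapsto z^{m+1}$.

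Removing a closed radius from $D$ leaves a set $\Omega$ whose preimage consists of sheets $\Omega_0,\dots,\Omega_m$, each mapped homeomorphically onto $\Omega$. For a point or an arc in $\Omega$, a subscript $0$ will denote its lift to $\Omega_0$.

Let another radius meet $\partial D$ at $p$ and $\partial D'$ at $o$, and let $c$ be a point strictly between $p$ and $o$. Put $g=[p,c]$ and $\varepsilon=[c,o]$. Choose a set $A=\{a_1,\dots,a_n\}$ of $n$ points in $\Omega\cap\Int D'$. Join $o$ to them by arcs in $\Omega\cap D'$, called \emph{legs}, which are disjoint apart from $o$ and leave $o$ in the order of their indices.

The group $F=\pi_1(D\but A,c)$ is free on loops $x_1,\dots,x_n$ in $\Omega$, where $x_i$ follows $\varepsilon$ and the $i$th leg, encircles $a_i$ and returns. With the appropriate orientations, the boundary of a small regular neighbourhood of the union of the legs $i_1<\dots<i_l$ represents the conjugacy class of $x_{i_1}\cdots x_{i_l}$.

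For $j=1,\dots,m$, let the tree $S_j\subset\Omega_j$ be the lift of the union of the legs that correspond to the letters of $r_j$. Put
$$S=S_1\cup\dots\cup S_m,\qquad \tilde A=f^{-1}(A),\qquad A'=\tilde A\but S,\qquad M=\tilde D\but(A'\cup S).$$
Note that $S$ misses the sheet $\Omega_0$.

\begin{lemma}\label{kernel}
The inclusion induces a surjection $\pi_1(M,c_0)\to\pi_1(\tilde D\but A',c_0)$. The image of its kernel $N$ under $f_*\colon\pi_1(M,c_0)\to F$ is the normal closure of $r_1,\dots,r_m$.
\end{lemma}

\begin{proof}
Up to homotopy, putting the trees $S_j$ back into $M$ attaches discs along the boundaries of their regular neighbourhoods. So the first map is onto, and $N$ is normally generated by these boundaries. Their images under $f$ are conjugate to $r_1,\dots,r_m$. Finally, $f_*$ is onto, because each $x_i$ lifts to a loop in $\Omega_0\cap M$. Hence $f_*(N)$ is the whole normal closure.
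\end{proof}

\subsection{The polyhedron}
Let
$$Y=\tilde D\x[-2,0]\ \cup_f\ D\x[0,1],$$
where $(z,0)$ is identified with $(f(z),0)$. We call $\tilde D\x\{-2\}$ the \emph{floor} and $D\x\{1\}$ the \emph{ceiling}. Let $\pi\colon Y\to D$ be the projection given by $f$ on the first piece and by the identity on the second. Consider the graph
$$T=A\x[0,1]\ \cup\ \tilde A\x[-1,0]\ \cup\ S\x\{-1\}\ \cup\ A'\x[-2,-1].$$
Thus the strands that belong to a relator merge at level $-1$ and stop there, while all other strands continue to the floor.

Choose a tree $\beta\subset f^{-1}(D')$ containing $A'$ and $o_0$, and put
$$\Gamma=T\cup\beta\x\{-2\},\qquad e=\varepsilon_0\x\{-2\}.$$
The graph $\Gamma$ lies in $\pi^{-1}(D')$. It is connected, because each component of $T$ contains a segment $\{a_i\}\x[0,1]$ and reaches the floor through the sheet $\Omega_0$.

\begin{lemma}\label{split}
$Y$ is collapsible. It also collapses onto $Y_1\cup e\cup Y_2$, where $Y_1=\pi^{-1}(g)$ and $Y_2=\pi^{-1}(D')$ are collapsible.
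\end{lemma}

\begin{proof}
Collapsing the vertical prisms over the simplices of $\tilde D$ from the floor upwards, we collapse $Y$ onto the ball $D\x[0,1]$. So $Y$ is collapsible, and so is $Y_2\cong Y$.

Over $D\but\{0\}$ the map $\pi$ is a PL bundle. Its fibre is a tree $J$, made of $m+1$ copies of $[-2,0]$ and one copy of $[0,1]$. The disc $D$ collapses onto $g\cup\varepsilon\cup D'$ across simplices that miss $0$. The bundle is trivial over each of them, so $Y$ collapses onto $\pi^{-1}(g\cup\varepsilon\cup D')$. Since $J$ collapses onto any of its vertices, $\pi^{-1}(\varepsilon)\cong\varepsilon\x J$ collapses onto $\pi^{-1}(\partial\varepsilon)\cup e$. Lastly, $Y_1\cong g\x J$ is collapsible.
\end{proof}

\section{Pushing through the branched covering}\label{pushing}

\subsection{Push}
Let $B$ be a disc, $Z\subset\Int B$ a finite disjoint union of trees (possibly points), $q$ a point of $\Int B\but Z$, and $\lambda$ a loop at $q$ in $\Int B\but Z$. A \emph{push along $\lambda$ rel $Z$} is the final map $h_1$ of an isotopy $h_t$ of $B$ such that $h_0=\id$, each $h_t$ fixes $\partial B\cup Z$ pointwise, and the track $t\mapsto h_t(q)$ is a loop homotopic to $\lambda$ in $B\but Z$. It is then also a push along $\lambda$ rel any smaller forest $Z'\subset Z$.

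The following lemma is classical \cite{Bi}. We include the proof for the sake of the PL setting.

\begin{lemma}\label{birman}
A push along $\lambda$ rel $Z$ exists. Any two such pushes are isotopic keeping $\partial B\cup Z\cup\{q\}$ fixed.
\end{lemma}

\begin{proof}
We use the isotopy extension theorem with parameters \cite{Hu}, applied to a point. It says that every PL map $\Lambda$ from a cube to $\Int B\but Z$ with $\Lambda(0)=q$ can be written as $\Lambda(s)=H_s(q)$, where $H_s$ is a PL family of homeomorphisms of $B$ fixed on $\partial B\cup Z$, and $H_0=\id$. A one-dimensional cube gives existence.

Given two isotopies $h_t$ and $h'_t$ as in the definition, let $\Lambda(s,t)$ be a homotopy of loops from the track of $h_t$ to that of $h'_t$. Write $\sim$ for isotopy keeping $\partial B\cup Z\cup\{q\}$ fixed. All four families
$$H_{0,t}^{-1}h_t,\qquad H_{1,t}^{-1}h'_t,\qquad H_{s,0},\qquad H_{s,1}$$
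fix $q$. They give, respectively, $h_1\sim H_{0,1}$, \ $h'_1\sim H_{1,1}H_{1,0}^{-1}$, \ $H_{1,0}\sim\id$ and $H_{1,1}\sim H_{0,1}$. Hence $h'_1\sim h_1$.
\end{proof}

\subsection{The loop of a word}
Fix pushes $\psi_1,\dots,\psi_n$ of the point $c\in D$ along $x_1,\dots,x_n$ rel $A$. For a word $w$, let $\psi_w$ be the composition of the maps $\psi_i^{\pm1}$ applied in the order of the letters of $w$; in particular, $\psi_\emptyset=\id$. Concatenating the isotopies, we see that $\psi_w$ is a push along $w$ rel $A$. Hence $\psi_w(g)$ is an arc from $p$ to $c$ that is homotopic in $D\but A$, rel endpoints, to $g$ followed by $w$. Put
$$\ell_w=g_0\x\{-2\}\ \cup\ \{p_0,c_0\}\x[-2,0]\ \cup\ \{p,c\}\x[0,1]\ \cup\ \psi_w(g)\x\{1\}.$$
This is a simple closed curve in $Y\but\Gamma$, and $e$ joins it to $\Gamma$ as required in \S\ref{locks}. Only its arc in the ceiling depends on $w$.

\begin{lemma}\label{group}
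If $\ell_w$ is null-homotopic in $Y\but T$, then $w=1$ in $G$.
\end{lemma}

\begin{proof}
Cut $Y\but T$ along the level $-1$, where it is the connected, bicollared surface $M$. The upper part deformation retracts vertically onto the copy of $D\but A$ in the ceiling. The lower part deformation retracts onto the copy of $\tilde D\but A'$ in the floor. By the Seifert--van Kampen theorem, $\pi_1(Y\but T)$ is the pushout of
$$F\xleftarrow{\ f_*\ }\pi_1(M)\longrightarrow\pi_1(\tilde D\but A').$$
By Lemma \ref{kernel}, this is $F/f_*(N)=G$.

The curve $\ell_\emptyset$ bounds the disc $g_0\x[-2,0]\cup g\x[0,1]$, which misses $T$. So $\ell_w$ is freely homotopic, up to orientation, to the loop $g^{-1}\cdot\psi_w(g)$ in the ceiling. This loop represents $w$.
\end{proof}

\begin{lemma}\label{straighten}
If $w=1$ in $G$, then there is a homeomorphism $\Phi$ of $Y$ that fixes $\Gamma\cup e$ pointwise and takes $\ell_\emptyset$ onto $\ell_w$, preserving orientation.
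\end{lemma}

\begin{proof}
By Lemma \ref{kernel} there is a loop $\tilde\lambda$ at $c_0$ in the interior of $M$ such that $\tilde\lambda$ is null-homotopic in $\tilde D\but A'$ and $\lambda=f\tilde\lambda$ represents $w$ in $F$. We may assume that $\tilde\lambda$ misses the branch point.

Let $\varphi$ be a push of $c$ along $\lambda$ rel $A\cup\{0\}$, given by an isotopy $\varphi_t$. Since this isotopy fixes the branch value $0$, it lifts to an isotopy $\tilde\varphi_t$ of $\tilde D$ with $\tilde\varphi_0=\id$ and $f\tilde\varphi_t=\varphi_tf$. By uniqueness of path lifting, $\tilde\varphi_t$ fixes $\partial\tilde D\cup\tilde A$. The track of $c_0$ is the lift of the track of $c$, so by homotopy lifting it is a loop homotopic to $\tilde\lambda$ in $\tilde D\but\tilde A$. Thus $\tilde\varphi=\tilde\varphi_1$ is a push of $c_0$ along $\tilde\lambda$ rel $\tilde A$.

Let $\theta$ be a push of $c_0$ along $\tilde\lambda$ rel $A'\cup S$. We now have three pairs of pushes:
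\begin{itemize}
\item $\id$ and $\theta$ are pushes of $c_0$ along $\tilde\lambda$ rel $A'$, because $\tilde\lambda$ is null-homotopic in $\tilde D\but A'$;
\item $\theta$ and $\tilde\varphi$ are pushes of $c_0$ along $\tilde\lambda$ rel $\tilde A$, because $\tilde A\subset A'\cup S$;
\item $\varphi$ and $\psi_w$ are pushes of $c$ along $\lambda$ rel $A$.
\end{itemize}
Lemma \ref{birman} joins each pair by an isotopy. View these three isotopies as level-preserving homeomorphisms of $\tilde D\x[-2,-1]$, $\tilde D\x[-1,0]$ and $D\x[0,1]$. They agree at level $-1$, and they are compatible with the gluing at level $0$ since $f\tilde\varphi=\varphi f$. So they define a homeomorphism $\Phi$ of $Y$.

By construction, $\Phi$ fixes the floor, the vertical segments of $T$, and the vertical segments of $\ell_\emptyset$. It fixes $S\x\{-1\}$ because $\theta$ fixes $S$. On the ceiling it equals $\psi_w$.
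\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $X_w=X(Y,\ell_w)$. It is $3$-dimensional, and it is contractible by Lemma \ref{lock}(a).

The data $Y$, $\Gamma$, $e$, $\gamma$ and $\psi_1,\dots,\psi_n$ do not depend on $w$, and can be chosen with rational coordinates. So from $w$ we can compute the polygonal arc $\psi_w(g)$, and then a triangulation $L_w$ of $Y$ in which $\ell_w$, $e$ and $\Gamma$ are subcomplexes. Attaching $b$ and the cone over the edge path $\omega$, and subdividing barycentrically twice, we obtain a triangulation $K_w$ of $X_w$.

(i)$\Rightarrow$(ii). The homeomorphism of Lemma \ref{straighten}, extended by the identity on $b$, takes the attaching path of $E$ in $X_\emptyset$ to that in $X_w$, up to reparametrization. So it extends conically over $E$.

(ii)$\Rightarrow$(iii). We have $\ell_\emptyset\subset\pi^{-1}(g)$ and $\Gamma\subset\pi^{-1}(D')$. Hence $X_\emptyset$ is collapsible by Lemmas \ref{split} and \ref{lock}(c).

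(iii)$\Rightarrow$(i). By Lemma \ref{lock}(b), $\ell_w$ is null-homotopic in $Y\but\Gamma\subset Y\but T$. Now apply Lemma \ref{group}.
\end{proof}

\section{Bounds}\label{bounds}

The polyhedra $X_w$ cannot disprove condition (iv) of Theorem \ref{effective}, since the collapsible ones are all homeomorphic. We therefore make them rigid.

\subsection{Rigid version}
To each triangle of $L_w$ attach two cones with new vertices, and call the resulting polyhedron $Y_w^+$. It collapses onto $Y$, so it is contractible. Put $X_w^+=X(Y_w^+,\ell_w)$.

\begin{lemma}\label{rigid}
(a) $X_w^+$ is collapsible if and only if $w=1$ in $G$.

(b) There is an algorithm that, given $w$ and a simplicial complex $L$, decides whether $|L|$ is PL homeomorphic to $X_w^+$.
\end{lemma}

\begin{proof}[Proof. (a)]
As $X_w^+$ collapses onto $X_w$, it is collapsible when $w=1$. Conversely, if it is collapsible, then $\ell_w$ is null-homotopic in $Y_w^+\but\Gamma$ by Lemma \ref{lock}(b). Sending each new vertex to the barycentre of its triangle defines a retraction $Y_w^+\to Y$ that takes $Y_w^+\but\Gamma$ into $Y\but\Gamma$. So $w=1$ by Lemma \ref{group}.
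\end{proof}

\begin{proof}[(b)]
Decompose $X_w^+$ into the following open cells: the open simplices of $L_w$; for each new tetrahedron, its interior and the part of its boundary outside $Y$; and the interiors of $b$ and $E$. The closure of each cell other than $E$ is a ball.

We claim that each of these cells is a union of open simplices in every triangulation of $X_w^+$. Each triangle of $Y_w^+$ lies either in exactly one tetrahedron or in at least three, and each vertex or edge of $Y_w^+$ lies in a triangle. Hence the points of $X_w^+$ that have a neighbourhood homeomorphic to $\mathbb R^3$ are exactly those of the open tetrahedra. In any triangulation this set is a union of open simplices, and so are its components. Thus each closed tetrahedron is a subcomplex, and so is its boundary.

Every simplex of $L_w$ is an intersection of closed tetrahedra of $Y_w^+$, so the claim follows for all cells in $Y_w^+$. In the complement of $Y_w^+$, the points of $b$, where three sheets meet, are those without a planar neighbourhood. This proves the claim.

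Consequently, if $|L|\cong X_w^+$, then the open simplices of $L$ can be labelled by the cells so that the following two conditions hold.
\begin{itemize}
\item For each cell $\sigma$ other than $E$, the simplices with labels in the closure of $\sigma$ form a PL ball of dimension $\dim\sigma$, whose interior consists of the simplices labelled $\sigma$.
\item Gluing the triangles labelled $E$ along their edges labelled $E$ gives a disc. Its interior maps bijectively onto the union of the simplices labelled $E$, and its boundary maps to the subdivided path $\omega$.
\end{itemize}
Conversely, from such a labelling one builds a PL homeomorphism $|L|\to X_w^+$ cell by cell, by conical extension. There are finitely many labellings, and each can be checked, since balls of dimension at most three are recognizable \cite{Ru}, \cite{Th}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{effective}]
Let $\dim K\le2$, and suppose that $|K|$ is collapsible. Remove triangles of $K$ together with free edges for as long as possible. Suppose that some triangles remain. They form a complex in which each edge lies in at least two triangles. Every subdivision of this complex has the same property, so none of its triangles can be removed in a collapse of a subdivision of $K$. This contradicts Whitehead's theorem.

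Thus $K$ collapses onto a contractible graph, so $K$ is collapsible. By \eqref{chain}, $(K^\flat)^*$ is constructible. Hence (i) implies (ii), (iii) with $\mu=1$, and (iv) with $\nu(t)=13t$, as $\#K^\flat\le13\,\#K$. The complex $\Sigma_2$ of Example \ref{sigma} shows that $\mu=0$ fails.

Now let $d\ge3$, and let $G$ have unsolvable word problem. Then (ii) fails by Theorem \ref{main}.

Constructibility of a finite poset is decidable, because the parts in each step are proper subsets. If (iii) held, we could decide whether $w=1$ by testing the duals of $K_w^{\flat k}$ for $k\le\mu(\#K_w)$. Indeed, one of them is constructible if $w=1$, and by Theorems \ref{fixed}(a) and \ref{main} none is if $w\ne1$.

Finally, suppose that (iv) holds. Given $w$, compute a triangulation $K$ of $X_w^+$. List all cell complexes $C$ of dimension at most three with $\#C\le\nu(\#K)$ and $C^*$ constructible. This is possible because spheres of dimension at most two are recognizable. Using Lemma \ref{rigid}(b), test whether some $|C^\flat|$ is PL homeomorphic to $X_w^+$. If $w=1$, the answer is yes, by Lemma \ref{rigid}(a) and (iv). If the answer is yes, then $X_w^+$ is collapsible by Theorem \ref{fixed}(a), and so $w=1$. We have solved the word problem in $G$, a contradiction.
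\end{proof}

\begin{remark}
The argument against (iii) applies the bound $\mu$ only to the complexes $K_w$ with $w=1$, and these all triangulate $X_\emptyset$. So the number of barycentric subdivisions needed has no computable bound even among the triangulations of one collapsible $3$-dimensional polyhedron. By \eqref{chain}, the same is true of the number needed to make the triangulation collapsible.
\end{remark}

\end{document}
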